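\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[Lengths and volume]{On marked length spectrum and volume in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a metric of nonpositive curvature on a closed manifold. We show that a nearby metric whose marked length spectrum is at least that of $g$ has larger volume, unless it is isometric to $g$. This is the local form of the Croke--Dairbekov--Sharafutdinov conjecture, which Guillarmou and Lefeuvre proved when the geodesic flow of $g$ is Anosov. Here no hyperbolicity is assumed, and the dimension and rank are arbitrary.
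\end{abstract}

\maketitle

\section{Introduction and the result}

Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $n\geq2$ and nonpositive sectional curvature. We write $\Gamma$ for its fundamental group and $d$ for the distance on the universal cover $\tM$. The marked length spectrum of $g$ is the function
$$\ell_g(\gamma)=\min_{x\in\tM}d(x,\gamma x),\qquad \gamma\in\Gamma.$$
It is defined in the same way for any other metric $g'$ on $M$, whose distance on $\tM$ we denote by $d'$.

\begin{definition}
The metric $g'$ dominates $g$ if $\ell_{g'}(\gamma)\geq\ell_g(\gamma)$ for all $\gamma\in\Gamma$.
\end{definition}

A conjecture of Croke, Dairbekov and Sharafutdinov (\cite{CDS}, see also \cite{CD}) says that in negative curvature a dominating metric has larger volume, unless the two metrics are isometric. It contains the Burns--Katok conjecture \cite{BK}. The volume inequality is known in a conformal class \cite{K}, on surfaces \cite{CD} (see \cite{CS} for Anosov Finsler surfaces), and for negatively curved locally symmetric $g$ \cite{BCG}. It also holds for flat tori \cite{BI}. Guillarmou and Lefeuvre \cite{GL} proved it for all $g'$ close to $g$, provided $g$ is nonpositively curved and has Anosov geodesic flow (see also \cite{GKL}).

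The purpose of this paper is to remove the Anosov assumption.

\begin{theorem}\label{main}
Let $(M,g)$ be a closed manifold of nonpositive curvature and let $N=12n^2+4n+4$. There is $\varepsilon>0$ with the following property. If a smooth metric $g'$ dominates $g$ and $\|g'-g\|_{C^N}<\varepsilon$, then
$$\Vol(g')\geq\Vol(g)+\|\psi^*g'-g\|_{C^0}^2$$
for some diffeomorphism $\psi$ isotopic to the identity. In particular $\Vol(g')>\Vol(g)$ unless $g'$ is isometric to $g$.
\end{theorem}

\begin{remark}
The theorem applies to rank one manifolds containing flats, to products, and to locally symmetric spaces of higher rank. The metric $g'$ may have positive curvature somewhere, and it may have conjugate points. After rescaling, the theorem says that every $g'$ near $g$ satisfies
$$\Vol(g')\geq\Big(\inf_{\gamma\neq1}\frac{\ell_{g'}(\gamma)}{\ell_g(\gamma)}\Big)^n\Vol(g),$$
with equality only if $g'$ is homothetic to $g$. The result is local, and we do not prove the global conjecture.
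\end{remark}

\begin{remark}
The proof in \cite{GL} uses the positive Liv\v sic theorem \cite{LT} and microlocal analysis of the Anosov flow. Neither is available here. Instead we construct subsolutions of a Hamilton--Jacobi equation on the unit tangent bundle by minimizing an action, in the manner of Ma\~n\'e \cite{M}. We then integrate against the Liouville measure, as E.~Hopf \cite{H} did with the Riccati equation. The solenoidal gauge is taken from \cite{Eb}, \cite{CDS}. The last step rests on the analysis of spherical harmonics due to Guillemin and Kazhdan \cite{GK} and to Paternain, Salo and Uhlmann \cite{PSU}.
\end{remark}

\section{Comparison of distances and a Poincar\'e inequality}

We first fix the gauge. Put $k=N-3$, and for a vector field $\xi$ let $\psi_\xi(x)=\exp_x\xi(x)$. The map $(\xi,g')\mapsto\dv_g(\psi_\xi^*g')$ is of class $C^1$ from $C^{k+1,1/2}\times C^{N}$ to $C^{k-1,1/2}$, and its values are orthogonal to the Killing fields. Its derivative in $\xi$ at $(0,g)$ is elliptic and self-adjoint, with the Killing fields as kernel. So the implicit function theorem gives a small zero $\xi$, which is smooth by elliptic regularity. Replacing $g'$ by $\psi_\xi^*g'$, we may assume that
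$$g'=g+f,\qquad \dv f=0,\qquad \|f\|_{C^k}\leq1,$$
and that $s=\|f\|_{C^0}$ is as small as we wish. Below, $C$ and the constants in $O(\cdot)$ depend only on $(M,g)$.

Let $\mu$ be the Liouville probability measure on the unit tangent bundle $SM$, and let $\|\cdot\|$ denote $L^2$ norms. We write $\phi_t$ for the geodesic flow, $X$ for its generator and $\nabla$ for the full horizontal gradient on $SM$, so that $Xu=\langle\nabla u,v\rangle$. Put $F(x,v)=\frac12f_x(v,v)$.

Suppose that the theorem fails, so that $s>0$ and $\Vol(g')<\Vol(g)+s^2$. Since $\Vol(g')-\Vol(g)=\frac12\int\operatorname{tr}f+O(s^2)$, we get
\begin{equation}\label{mean}
\int F\,d\mu\leq Cs^2.
\end{equation}
We are going to deduce that
\begin{equation}\label{goal}
\|f\|\leq C\sigma^{1/4}s,\qquad\text{where }\sigma=s^{1/(6n+2)}.
\end{equation}
This is impossible for small $s$. Indeed, interpolation gives $s\leq C\|f\|^{2k/(2k+n)}$, and $(1+\frac1{24n+8})\frac{2k}{2k+n}>1$ because $k>12n^2+4n$.

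In proving (\ref{goal}) we may pass to a fixed finite cover of $M$. By rank rigidity \cite{B1}, \cite{BS} and Eberlein's splitting theorems \cite{E1}, \cite{E2}, we can then assume that
$$\tM=\mathbf R^{n_0}\times M_1\times\dots\times M_m,$$
that $\Gamma$ acts on $\mathbf R^{n_0}$ by translations, and that it acts on $M_1\times\dots\times M_m$ through a product $\Gamma_1\times\dots\times\Gamma_m$. Here each $M_i/\Gamma_i$ is a closed manifold. It either has rank one, or is locally symmetric of noncompact type with $\Gamma_i$ in the identity component of the isometry group.

Let $\Min(\gamma)$ be the set on which $d(x,\gamma x)$ is minimal.

\begin{lemma}\label{closing}
For any $x,y\in\tM$ there are $\gamma\in\Gamma$ and $p\in\Min(\gamma)$ such that $d(p,x)\leq C$ and $d(\gamma p,y)\leq C$.
\end{lemma}

\begin{proof}
Fix a point $o$. By cocompactness it suffices to find a finite set $A\subset\Gamma$ such that for every $\gamma$ one of the sets $\Min(\gamma a)$, $a\in A$, meets a fixed ball about $o$. Minimal sets split as products, so we may treat each $\Gamma_i$ separately.

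In the symmetric case $\Gamma_i$ is Zariski dense. The theorem of Abels, Margulis and Soifer \cite{AMS} gives a finite set $A$ and a compact set of pairs of opposite chambers at infinity, such that for every $\gamma$ some $\gamma a$ is loxodromic with its attracting and repelling chambers in this compact set. The flat joining the two chambers lies in $\Min(\gamma a)$ and meets a fixed ball.

In the rank one case, call two points at infinity linked if they are joined by a geodesic which bounds no flat half-plane. We use the following facts from \cite[III.3.1--3.4]{B2}.
\begin{itemize}
\item Being linked is an open condition.
\item Axial elements $b\in\Gamma_i$ with linked endpoints $b^\pm$ exist, and their pairs of endpoints are dense. The point $b^+$ is linked to every other point, and $b^j\eta\to b^+$ for $\eta\neq b^-$.
\item If $\gamma_jo$ and $\gamma_j^{-1}o$ converge to linked points, then for large $j$ the elements $\gamma_j$ have axes meeting a fixed ball.
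\end{itemize}
Enumerate $\Gamma_i$. If the claim fails, there are $\gamma_j$ such that $\Min(\gamma_ja)$ misses the ball $B(o,j)$ for the first $j$ elements $a$. Along a subsequence $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$ at infinity. Choose $b$ as above with $b^+\neq\xi$ and $b^-\neq\eta$. For large $q$ the points $\xi$ and $b^q\eta$ are linked. Then the elements $\gamma_jb^{-q}$ have axes meeting a fixed ball, a contradiction.
\end{proof}

\begin{lemma}\label{distance}
For all $x,y\in\tM$ we have $d'(x,y)\geq d(x,y)-C\sqrt s$.
\end{lemma}

\begin{proof}
Extend the segment $[x,y]$ by $R=s^{-1/2}$ at both ends, and apply Lemma \ref{closing} to the new endpoints. We obtain points $p$ and $q=\gamma p$. By comparison with the Euclidean plane, the broken geodesics $pxy$ and $pyq$ turn by angles $O(1/R)$. If a broken geodesic with two sides turns by $\beta$, then by convexity of the distance its length exceeds the distance between its ends by at most $1-\cos\beta$ times the shorter side. Therefore
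$$d(p,x)+d(x,y)+d(y,q)\leq d(p,q)+C/R.$$
On the other hand, domination gives
$$d(p,q)=\ell_g(\gamma)\leq d'(p,q)\leq d'(x,y)+(1+s)\big(d(p,x)+d(y,q)\big).$$
Hence $d(x,y)-d'(x,y)\leq C/R+CsR$.
\end{proof}

\begin{lemma}[Horizontal Poincar\'e inequality]\label{poincare}
For every Lipschitz function $u$ on $SM$ there is a function $\bar u$, invariant under parallel transport, such that $\|u-\bar u\|\leq C\|\nabla u\|$. The sup norm of $\bar u$ and its Lipschitz constant on the fibers do not exceed those of $u$.
\end{lemma}

\begin{proof}
We first check that the holonomy group is compact. It is trivial on $\mathbf R^{n_0}$ and normalizes the compact restricted holonomy group $H_0$. So it is enough to see that $H_0$ has finite index in its normalizer in $O(n-n_0)$. Otherwise some nonzero skew endomorphism commutes with the holonomy algebra and is orthogonal to it. On some irreducible de Rham factor it is then a multiple of a parallel complex structure with zero Ricci form. That factor is Ricci flat and nonpositively curved, hence flat, which is absurd.

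Thus the bundle $P$ of orthonormal frames obtained from a given frame by parallel transport is a compact manifold. The standard horizontal vector fields preserve its natural probability measure, and $P$ is their orbit. By the orbit theorem \cite{S}, for any $b_0,b_1\in P$ there is a composition $\Psi_t$, $t=(t_1,\dots,t_j)$, of their flows such that $t\mapsto\Psi_tb_0$ is a submersion at some point sent to $b_1$. For a Lipschitz function $U$ on $P$ we have $\|U\circ\Psi_t-U\|\leq\sum|t_i|\,\|\nabla U\|$. Squaring and integrating in $t$, we bound the integral of $|U(b)-U(b')|^2$ near $(b_0,b_1)$ by $C\|\nabla U\|^2$. By compactness the same bound holds for the integral over $P\times P$.

Now apply this to $U(b)=u(b\xi)$ for each $\xi\in S^{n-1}$, put $\bar u(b\xi)=\int_Pu(b'\xi)\,db'$, and integrate in $\xi$.
\end{proof}

\section{Almost geodesic paths}

By a path we mean a piecewise $C^1$ curve $z(t)=(x(t),v(t))$, $0\leq t\leq T$, in $SM$. We lift it to $S\tM$ when measuring distances. Put $h=\dot x-v$ and let $\dot v$ be the covariant derivative of $v$. For an interval $I$ define
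$$L(I)=\int_I\langle\dot x,v\rangle\,dt,\qquad E(I)=\int_I\big(|h|^2+|\dot v|\big)\,dt.$$
We call $E(I)$ the energy, and take its density to be zero outside $[0,T]$. For $I=[0,T]$ we simply write $L$ and $E$. Paths of zero energy are orbits of the geodesic flow. Throughout this section $E$ is smaller than a suitable constant depending on $(M,g)$.

\begin{lemma}\label{short}
Let $l$ be a complete geodesic through $x(0)$ and $x(T)$.

(a) The curve $x(t)$ stays within distance $C(\sqrt{ET}+ET)$ of $l$.

(b) Suppose that $ET\leq2$. Let $p(x)$ be the arclength coordinate of the projection of $x$ to $l$. For a suitable orientation of $l$ and all $t$,
$$p(x(t))-p(x(0))=L([0,t])+O(E).$$
\end{lemma}

\begin{proof}
We may assume $E>0$. Let $\delta$ be the distance to $l$.

(a) Put $a=\sqrt{ET}$. The function $\chi=\sqrt{a^2+\delta^2}$ is smooth, convex and $1$-Lipschitz. Since $\Hess\delta^2\leq C(1+\delta)$, we have $\Hess\chi\leq C(1+1/a)$. Along the path,
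$$\frac d{dt}\,d\chi(v)=\Hess\chi(v+h,v)+d\chi(\dot v)\geq-\tfrac14\Hess\chi(h,h)-|\dot v|.$$
So $d\chi(v)$ decreases by at most $\eta=C(1+1/a)E$ on any interval. Given $t$, either $d\chi(v)\leq\eta$ on $[0,t]$ or $d\chi(v)\geq-\eta$ on $[t,T]$. Since $\chi=a$ at both ends and $\int|h|\leq a$, we obtain $\chi(x(t))\leq2a+\eta T$, as required.

(b) Now $\delta\leq C$ along the path. Let $H$ be the Hessian of $\delta^2/2$, and write $H(w)=H(w,w)$. The differential of $\delta^2/2$ vanishes at both ends of the path. Differentiating its value on $v$ as above, we get
\begin{equation}\label{hess}
\int_0^TH(v)\,dt\leq\int_0^T\big(H(h)+C|\dot v|\big)\,dt\leq CE.
\end{equation}

Parametrize the perpendicular from $l$ to $x$ by $[0,1]$, and let $e$ be the parallel transport of $\dot l$ along it. Moving $x$ with velocity $w$ produces a Jacobi field $Y$ with
$$Y''=SY,\qquad Y(0)=dp(w)e,\qquad\langle Y'(0),e\rangle=0,\qquad Y(1)=w,$$
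where $0\leq S\leq C$. Thus
$$H(w)=\int_0^1\big(|Y'|^2+\langle SY,Y\rangle\big),\qquad|Y-dp(w)e|\leq\sqrt{H(w)}.$$
In particular the component of $w$ orthogonal to $e$ has length at most $\sqrt{H(w)}$.

Suppose that $H(v)\leq1/4$. Then $|\langle v,e\rangle|\geq\sqrt3/2$ and $|dp(v)|\geq1/2$, and the formulas for $w=v$ give $\int_0^1\langle Se,e\rangle\leq CH(v)$. Since $\langle Y,e\rangle''=\langle SY,e\rangle$, it follows that
$$|\langle w,e\rangle-dp(w)|\leq C\sqrt{H(v)H(w)}$$
for every $w$. If moreover $\langle v,e\rangle>0$, then $\langle v,e\rangle=1-O(H(v))$, and for $w=v+h$ we obtain
\begin{equation}\label{speed}
|\langle\dot x,v\rangle-dp(\dot x)|\leq C\big(H(v)+|h|^2\big).
\end{equation}
When $H(v)>1/4$, inequality (\ref{speed}) is trivial.

It remains to see that $\langle v,e\rangle$ has the same sign at all times when $H(v)\leq1/4$. Otherwise it would change by $\sqrt3$ on an interval inside which $H(v)>1/4$. By (\ref{hess}) this interval has length $O(E)$. The derivative of $\langle v,e\rangle$ is $O(1+|h|+|\dot v|)$, so the change is $O(E)$, a contradiction. We orient $l$ accordingly and integrate (\ref{speed}).
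\end{proof}

\begin{lemma}\label{long}
For a path of any duration,
$$d(x(0),x(T))\geq L-C(E+E^2T).$$
\end{lemma}

\begin{proof}
By Lemma \ref{short} we may assume $ET>1$. Starting from $0$, choose consecutive intervals $I_j$ with $E(I_j)|I_j|=1$ until the energy is exhausted. The last one may extend beyond $T$. Then $\sum1/|I_j|=E$. The function
$$\lambda(t)=\min\Big(T,\ \min_j\big(|I_j|+\dist(t,I_j)\big)\Big)$$
is $1$-Lipschitz, and
$$\lambda\geq\frac1E,\qquad\int_0^T\frac{dt}{\lambda^2}\leq\frac1T+\sum_j\frac3{|I_j|}\leq4E.$$
Let $J(t)$ be the interval of length $\lambda(t)/2$ centered at $t$. Every $I_j$ meeting it has length at least $3\lambda(t)/4$, so there are at most two of them. Hence $E(J(t))\leq3/\lambda(t)$, and Lemma \ref{short}(b) applies on every subinterval of $J(t)\cap[0,T]$.

Choose $0=t_0<\dots<t_q=T$ so that all the integrals $\int_{t_i}^{t_{i+1}}dt/\lambda$ lie between $1/200$ and $1/100$. Put $\lambda_i=\lambda(t_i)$, $x_i=x(t_i)$ and $L_i=L([t_i,t_{i+1}])$. Then $t_j\in J(t_i)$ for $|j-i|\leq3$. Also $L_i=t_{i+1}-t_i+O(1)$ is comparable to the large number $\lambda_i$, and $\sum1/\lambda_i\leq CE$.

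For $0<i<q$ let $y_i$ be the point of the segment $[x_{i-1},x_{i+1}]$ at distance $L_{i-1}$ from $x_{i-1}$. Put $y_0=x_0$ and $y_q=x_q$. Lemma \ref{short} gives
$$d(y_i,x_i)\leq C,\qquad d(y_i,x_{i+1})=L_i+O(1/\lambda_i).$$
Applying it also on $[t_{i-1},t_{i+2}]$, we get
\begin{align*}
d(y_i,y_{i+1})&\geq d(x_{i-1},x_{i+2})-d(x_{i-1},y_i)-d(y_{i+1},x_{i+2})\\
&\geq L_i-C/\lambda_i.
\end{align*}
For $i=0$ and $i=q-1$ the resulting bound is immediate. So the polygon $y_0\dots y_q$ has length at least $L-CE$.

The points $y_{i\pm1}$ are at bounded distance from the ends of a segment through $y_i$, so the polygon turns by $O(1/\lambda_i)$ at $y_i$. Its total turning $\Theta$ is therefore at most $CE$. By convexity, the angle between the polygon and the gradient of $d(y_0,\cdot)$ does not increase along a side, so it never exceeds $\Theta$. Thus $d(y_0,y_q)\geq(L-CE)\cos\Theta$. Since $L\leq2T$, the lemma follows.
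\end{proof}

\begin{lemma}\label{direction}
Let $\theta$ be small. Suppose that $E\leq\theta$ and that $E([T-t,T])\leq\theta^2t$ for all $t$. Then the segment from $x(0)$ to $x(T)$ arrives at an angle at most $C\theta\log(2+T)$ with $v(T)$. The same holds with the two ends interchanged.
\end{lemma}

\begin{proof}
Let $\nu(t)$ be the final direction of the segment from $x(T-t)$ to $x(T)$. On $[T-t,T]$ we have $\int|h|\leq\theta t$, so by Lemma \ref{long} this segment has length $t(1+O(\theta))$.

For $t\leq1$, Gronwall's inequality shows that $x(T-t)$ is within $C\theta t$ of $\exp(-tv(T))$. Hence $|\nu(t)-v(T)|\leq C\theta$.

For $t>1$, Lemma \ref{short}(a) shows that $x(T-t/2)$ is within $C\theta t$ of the line containing the segment. Its distance from either end is at most $t/2+\theta t$, so it is within $C\theta t$ of the midpoint. Hence $|\nu(t)-\nu(t/2)|\leq C\theta$. It remains to sum over dyadic scales. For the other end, consider the path $(x(T-t),-v(T-t))$.
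\end{proof}

\section{Hamilton--Jacobi inequalities}

Given a bounded upper semicontinuous function $W$ on $SM$ and a number $\Lambda>0$, we define the action of a path as $\int_0^TW(z(t))\,dt+\Lambda E$.

\begin{lemma}\label{hj}
Suppose that for every path the difference $u(z(T))-u(z(0))$ is at most the action. Then $u$ is Lipschitz, it is $\Lambda$-Lipschitz on the fibers, and
$$Xu+\frac{|\nabla u|^2}{4\Lambda}\leq W\quad\text{a.e.},\qquad\|\nabla u\|^2\leq4\Lambda\int W\,d\mu.$$
\end{lemma}

\begin{proof}
Horizontal paths of unit speed and very fast paths in a fiber give the Lipschitz bounds. At a point of differentiability, short horizontal paths give $Xu+\langle\nabla u,h\rangle\leq W+\Lambda|h|^2$ for all $h$. Take $h=\nabla u/2\Lambda$. The last inequality follows by integration, since $\mu$ is invariant.
\end{proof}

We apply this lemma twice. The first application shows that the loss $\sqrt s$ in Lemma \ref{distance} is rare.

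\begin{lemma}\label{first}
There is a continuous function $w$ on $SM$, which is $Cs^{-1/2}$-Lipschitz on the fibers, such that
$$|w|\leq C\sqrt s,\qquad\|w\|^2\leq Cs^{3/2}.$$
Moreover, for a geodesic segment from $x$ to $y$ in $\tM$, with initial and final unit vectors $z_-$ and $z_+$,
\begin{equation}\label{chord}
d'(x,y)\geq(1-Cs^2)\,d(x,y)+w(z_+)-w(z_-).
\end{equation}
\end{lemma}

\begin{proof}
Along any path we have
$$|\dot x|_{g'}\leq\tfrac12\big(1+g'(\dot x,\dot x)\big)\leq\langle\dot x,v\rangle+F+s^2+|h|^2.$$
Therefore, for $I=[t_0,t_1]$,
\begin{equation}\label{length}
\int_IF\,dt\geq d'(x(t_0),x(t_1))-L(I)-s^2|I|-E(I).
\end{equation}

Take $W=F+C_1s^2$ and $\Lambda=C_1s^{-1/2}$ with a large constant $C_1$. We allow a path to carry finitely many marked, non-overlapping intervals of zero energy. On a marked interval we replace $\int F$ in the action by the value of $d'-d$ at its endpoints. By the triangle inequality, (\ref{length}) remains true for the modified integral, provided $t_0$ and $t_1$ are not interior to marked intervals.

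Cut a marked path at the first times when its energy reaches $s,2s,\dots$. By (\ref{length}) and Lemmas \ref{distance} and \ref{long}, each piece $I$ has action at least
$$-C\sqrt s+(C_1-C)s^2|I|+(\Lambda-C)E(I).$$
For large $C_1$ this is nonnegative on all pieces but the last. So every marked path has action at least $-C\sqrt s$.

Let $u(z)$ be the infimum of the actions of marked paths ending at $z$. Then $-C\sqrt s\leq u\leq0$. By concatenation $u$ satisfies the hypothesis of Lemma \ref{hj}, and (\ref{mean}) gives $\|\nabla u\|^2\leq Cs^{3/2}$. Appending a marked segment gives (\ref{chord}) with $u$ in place of $w$. We take $w=u-\bar u$, with $\bar u$ from Lemma \ref{poincare}. This does not affect (\ref{chord}), since $\bar u(z_+)=\bar u(z_-)$.
\end{proof}

With this function alone, the argument of the next section would only give $\|f\|\leq Cs$, which is no information. The second application gains a power of $s$.

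\begin{lemma}\label{second}
There is a Lipschitz function $u$ on $SM$ such that
$$|u|\leq C\sqrt s,\qquad\|u\|+\|\nabla u\|\leq C\sigma^{1/2}s^{3/4},$$
and the function $r=F-Xu$ satisfies
$$r\geq-s\quad\text{a.e.},\qquad\int|r|\,d\mu\leq Cs^2.$$
\end{lemma}

\begin{proof}
Put $\theta=s/\sigma$ and $a=\sigma\sqrt s$. Let $B$ be the open set of those $z\in SM$ for which $|w(z')|>a$ at some $z'$ in the same fiber, making an angle less than $s/\sigma^2$ with $z$.

In each fiber take a maximal $s/\sigma^2$-separated subset of $\{|w|\geq a\}$. The closed balls of radius $2s/\sigma^2$ about its points cover the fiber of $\overline B$. The balls of radius $\sigma s/C$ are disjoint, and $|w|\geq a/2$ on them. By Chebyshev's inequality,
\begin{equation}\label{bad}
\mu(\overline B)\leq C\sigma^{-3(n-1)}\frac{s^{3/2}}{a^2}=C\sigma^2.
\end{equation}

Now take
$$W=F+C_2s^2+C_2\theta^2\mathbf 1_{\overline B},\qquad\Lambda=C_2\,\sigma s^{-1/2}$$
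with a large constant $C_2$. We claim that every path has action at least $-C\sqrt s$.

Call a time $t$ bad if $z(t)\in B$, or if $E(I)>\theta^2|I|$ for some open interval $I$ containing $t$. Call the other times good. The set $O$ of bad times is open in $[0,T]$, and the Hardy--Littlewood maximal inequality gives
\begin{equation}\label{times}
\theta^2|O|\leq\theta^2\int_0^T\mathbf 1_B(z(t))\,dt+2E.
\end{equation}

Put $m(t)=E([0,t])+s^3t$. First cut $[0,T]$ each time $m$ increases by $s$. Then, for every component of $O$ which contains one of these cuts, delete the cuts inside it, cut at its endpoints, and cut inside it each time $m$ increases by $\theta$. The resulting partition has the following properties.
\begin{itemize}
\item Every piece $I$ has $|I|\leq s^{-3}$. Either $E(I)\leq s$, or else $E(I)\leq\theta$ and the interior of $I$ lies in $O$.
\item Apart from $0$ and $T$, there are at most $2m(T)/s$ cuts at good times and at most $m(T)/\theta$ cuts at bad times.
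\end{itemize}

For each piece $I$ consider the geodesic segment joining its ends, with initial and final vectors $z_\pm(I)$. If the ends coincide, take $z_+=z_-$. Suppose that an endpoint $t$ of $I$ is good. By Lemma \ref{direction}, the corresponding vector $z_\pm(I)$ makes an angle at most $C\theta\log(1/s)<s/\sigma^2$ with $z(t)$. Since $z(t)\notin B$, we have $|w|\leq a$ at this vector. At the other endpoints we use $|w|\leq C\sqrt s$. Thus
\begin{align*}
\sum_I\big|w(z_+(I))-w(z_-(I))\big|&\leq C\sqrt s+C\Big(\frac as+\frac{\sqrt s}\theta\Big)m(T)\\
&\leq C\big(\sqrt s+\sigma s^{-1/2}E+s^2T\big).
\end{align*}
Also
$$\sum_IE(I)^2|I|\leq s^2T+\theta^2|O|,$$
and the total length of the segments is at most $2T+E$. Apply (\ref{length}), (\ref{chord}) and Lemma \ref{long} to each piece, and sum using (\ref{times}). We obtain
$$\int_0^TF\,dt\geq-C\Big(\sqrt s+s^2T+\theta^2\int_0^T\mathbf 1_B(z(t))\,dt+\sigma s^{-1/2}E\Big).$$
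This proves the claim for large $C_2$.

Let $u_0(z)$ be the infimum of the actions of paths ending at $z$, and put $u=u_0-\bar u_0$. Then $|u|\leq C\sqrt s$. By (\ref{mean}) and (\ref{bad}) we have $\int W\,d\mu\leq Cs^2$, so Lemmas \ref{hj} and \ref{poincare} give the bound on $\|u\|+\|\nabla u\|$. Finally $r\geq F-W\geq-s$, and
$$\int|r|\,d\mu\leq\int F\,d\mu+2\int(W-F)\,d\mu\leq Cs^2.\qedhere$$
\end{proof}

\section{Spherical harmonics and the end of the proof}

A function $U$ on $SM$ has an expansion $U=\sum U_j$ in spherical harmonics on the fibers. One has $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. We need the following result of \cite[Section 5]{PSU}: in nonpositive curvature,
\begin{equation}\label{beurling}
\|X_-U_j\|\leq D_j\|X_+U_j\|,\qquad j\geq2,
\end{equation}
where $D_j=1$ if $n\neq3$, and $D_j^2=1+\frac1{(j+1)^2(2j-1)}$ if $n=3$. Notice that $\prod D_j<\infty$.

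The horizontal Laplacian $\Delta=\nabla^*\nabla$ preserves the degree. In degree $j$ it is the elliptic connection Laplacian on trace-free symmetric $j$-tensors. By the Ricci identity, $[\Delta,X]U$ is a sum of terms of the form
$$R*\nabla^v\nabla U,\qquad\nabla R*\nabla^vU,\qquad R*\nabla U,$$
where $R$ is the curvature tensor and $\nabla^v$ is the vertical gradient. The commutator changes the degree by $\pm1$, and $\nabla^v$ has norm $O(j)$ in degree $j$. Hence, for $K\geq1$,
\begin{equation}\label{comm}
\sum_{j\leq2K}\big\|([\Delta,X]U)_j\big\|^2\leq CK^2\big(\|U\|+\|\nabla U\|\big)^2.
\end{equation}

Take $u$ and $r$ from Lemma \ref{second}. The remainder $r$ is small in $L^1$, and we make it small in $L^2$ by averaging along the flow. Put
$$\tilde r=\int_0^1r\circ\phi_t\,dt,\qquad\rho=\int_0^1(1-t)\,r\circ\phi_t\,dt.$$
Then $X(u-\rho)=F-\tilde r$ in the sense of distributions. Both $|\tilde r|$ and $|\rho|$ are bounded by $\int_0^1|r|\circ\phi_t\,dt$. This function has integral at most $Cs^2$. Since $|r|\leq r+2s$, it is almost everywhere at most $3s+2\sup|u|\leq C\sqrt s$. Therefore
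$$\|\tilde r\|+\|\rho\|\leq Cs^{5/4}.$$

Next we smooth in the horizontal directions. Put
$$K=\sigma^{1/2}s^{-1/2},\qquad Q=(1+K^{-2}\Delta)^{-1},\qquad U=Q(u-\rho).$$
Every $U_j$ is of Sobolev class $H^2$. Since $\|\nabla Qu\|\leq\|\nabla u\|$ and $\|\nabla Q\rho\|\leq K\|\rho\|$, we have
\begin{equation}\label{grad}
\|U\|+\|\nabla U\|\leq CKs^{5/4}.
\end{equation}
Commuting $X$ with $Q$ gives
\begin{equation}\label{transport}
XU=QF+\zeta,\qquad\zeta=-Q\tilde r+K^{-2}Q[\Delta,X]U.
\end{equation}
By (\ref{comm}), (\ref{grad}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{error}
\sum_{j\leq2K}\|\zeta_j\|\leq CK^{1/2}s^{5/4}=C\sigma^{1/4}s.
\end{equation}
Since $\sum\|X_+U_j\|^2\leq\|\nabla U\|^2$, there is an odd $q\in[K,2K]$ with
$$\|X_+U_q\|\leq CK^{-1/2}\|\nabla U\|\leq C\sigma^{1/4}s.$$

The function $QF$ has harmonics of degrees $0$ and $2$ only. So for odd $j\geq3$ equation (\ref{transport}) gives $X_+U_j+X_-U_{j+2}=\zeta_{j+1}$, and by (\ref{beurling})
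$$\|X_+U_j\|\leq D_{j+2}\|X_+U_{j+2}\|+\|\zeta_{j+1}\|.$$
Iterating from $j=3$ to $j=q-2$ and using (\ref{error}), we find
$$\|X_-U_3\|\leq D_3\|X_+U_3\|\leq C\sigma^{1/4}s.$$

The components of (\ref{transport}) of degrees $0$ and $2$ add up to
$$QF=XU_1+X_-U_3-\zeta_0-\zeta_2.$$
By interpolation $\|f\|_{C^2}\leq C\sqrt s$, so $\|F-QF\|\leq K^{-2}\|\Delta F\|\leq Cs^{3/2}/\sigma$. Altogether,
$$\|F-XU_1\|\leq C\sigma^{1/4}s.$$

Now $2U_1$ is a $1$-form $\omega$, and $2XU_1$ is the quadratic form of its symmetrized covariant derivative $D\omega$. Thus $\|f-D\omega\|\leq C\sigma^{1/4}s$. Since $\dv f=0$, the tensor $f$ is orthogonal to $D\omega$, and hence $\|f\|\leq\|f-D\omega\|$. This is (\ref{goal}), and Theorem \ref{main} is proved.

\end{document}
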